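\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{construction}[theorem]{Construction}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}

\begin{document}

\title{Partitioning edge-coloured graphs of given independence number into monochromatic cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A theorem of P\'osa says that a graph with independence number $\alpha$ can be partitioned into at most $\alpha$ cycles. We determine, up to an absolute constant factor, what happens when the edges have $r\geq2$ colours and the cycles must be monochromatic: $O(\alpha r\log r)$ cycles always suffice, and for all $\alpha$ and $r$ this many may be needed. This settles the order of magnitude in a problem of S\'ark\"ozy, who had proved the bound $O((\alpha r)^2\log(\alpha r))$. The case $\alpha=1$ is the problem of Erd\H{o}s, Gy\'arf\'as, and Pyber. Nothing is assumed about the order or the density of the graph. The main tool is that in any $r$-edge coloured bipartite graph with one class $Cr^3$ times as large as the other, some vertex of the large class has its whole neighbourhood covered by $r$ disjoint monochromatic cycles.
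\end{abstract}

\section{Introduction}
Let $G$ be a graph whose edges have been coloured with $r$ colours. Into how few monochromatic cycles can its vertex set be partitioned? As usual in this subject, single vertices and single edges count as cycles. For $r=1$, P\'osa~\cite{Posa} proved that $\alpha(G)$ cycles are enough, where $\alpha(G)$ is the independence number. A disjoint union of cliques shows that this is sharp.

Let $p(\alpha,r)$ be the least $p$ such that every $r$-edge coloured graph with independence number at most $\alpha$ has a partition into at most $p$ monochromatic cycles. Thus $p(\alpha,1)=\alpha$, while $p(1,r)$ concerns complete graphs. Two conjectures have guided the study of this function.

\begin{conjecture}[Erd\H{o}s, Gy\'arf\'as \& Pyber, \cite{EGP}]\label{conjEGP}
For every $r$ we have $p(1,r)=r$.
\end{conjecture}

\begin{conjecture}[S\'ark\"ozy, \cite{Sarkozy}]\label{conjS}
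For every $\alpha$ and $r$ we have $p(\alpha,r)=\alpha r$.
\end{conjecture}

Conjecture~\ref{conjEGP} strengthens a conjecture of Gy\'arf\'as~\cite{Gyarfas} about paths. It holds for $r=2$ by a theorem of Bessy and Thomass\'e~\cite{BT}, and an approximate form of Conjecture~\ref{conjS} for $r=2$ was proved by Balogh, Bar\'at, Gerbner, Gy\'arf\'as, and S\'ark\"ozy~\cite{BBGGS}. Pokrovskiy~\cite{Pokrovskiy} proved the path conjecture for three colours, but showed that Conjecture~\ref{conjEGP} fails for every $r\geq3$. His colourings need just one extra cycle. Recently Li and Wang~\cite{LW} found colourings of complete graphs which need $\Omega(r\log\log r)$ paths, and colourings of balanced complete bipartite graphs which need $\Omega(r\log r)$. Liu and Wu~\cite{LiuWu} showed that the path conjecture fails already for four colours. These results leave the problem of finding the true order of $p(\alpha,r)$.

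In the other direction, it was proved in~\cite{EGP} that $p(1,r)=O(r^2\log r)$. Gy\'arf\'as, Ruszink\'o, S\'ark\"ozy, and Szemer\'edi~\cite{GRSS} used the Regularity Lemma to reduce this to $O(r\log r)$ for complete graphs which are sufficiently large in terms of $r$. For general graphs there is the following bound.

\begin{theorem}[S\'ark\"ozy, \cite{Sarkozy}]
For $\alpha\geq 1$ and $r\geq2$ we have $p(\alpha,r)=O\big((\alpha r)^2\log(\alpha r)\big)$.
\end{theorem}

Our main result is a bound which is linear in $\alpha$, like P\'osa's, and which has the best possible dependence on $r$. It is proved in Section~3.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for $r\geq2$, every $r$-edge coloured graph $G$ has a vertex-partition into at most $C\alpha(G)\,r\log r$ monochromatic cycles.
\end{theorem}

To see that Theorem~\ref{main} is optimal, we prove the following in Section~2.

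\begin{theorem}\label{lower}
For all sufficiently large $r$, there are arbitrarily large $r$-edge coloured complete graphs with no vertex-partition into at most $\frac1{100}r\ln r$ monochromatic paths.
\end{theorem}

Taking disjoint unions gives $p(\alpha,r)\geq\alpha\,p(1,r)$, so the two theorems determine the order of $p(\alpha,r)$.

\begin{corollary}\label{order}
We have $p(\alpha,r)=\Theta(\alpha r\log r)$, uniformly over all $\alpha\geq1$ and $r\geq2$.
\end{corollary}

P\'osa's theorem is proved by finding a cycle which contains a vertex and all its neighbours. Deleting this cycle lowers the independence number. We shall need a coloured version of this step.

\begin{theorem}\label{neighbourhood}
There is an absolute constant $C_1\geq1$ with the following property. Let $G$ be an $r$-edge coloured bipartite graph with classes $U$ and $R\neq\emptyset$, where $|R|\geq C_1r^3|U|$. Then, for some $x\in R$, the neighbourhood of $x$ can be covered by at most $r$ vertex-disjoint monochromatic cycles, each of which is a single vertex of $U$ or alternates between $U$ and $R$.
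\end{theorem}

When $G$ is complete bipartite, the cycles cover all of $U$, and $r$ of them may be necessary. In this case $r^2$ cycles were obtained in~\cite{EGP}, and $O(r)$ cycles were obtained in~\cite{GRSS2} for graphs which are large in terms of $r$. The point of Theorem~\ref{neighbourhood} is that $G$ is arbitrary. For instance it may have large girth, and then the cycles have to wander far from $x$ without meeting one another.

The proof of Theorem~\ref{main} proceeds in rounds, each modelled on the absorbing argument of~\cite{EGP}. We set aside a structure containing a set $R$, any part of which may later be taken away. We then remove long cycles greedily until few vertices are left. Finally we apply Theorem~\ref{neighbourhood} many times. This need not cover the remaining vertices, but it produces a large independent set in $R$ with no uncovered neighbours. The resulting fall in the independence number pays for the round.

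\section{Colourings which need $\Omega(r\log r)$ paths}
In this section we prove Theorem~\ref{lower}. Colouring by means of random injections is an idea of Li and Wang~\cite{LW}. We use it twice on each edge, once from either end, so that both ends are hard to cover.

Here and later we use Chernoff's bounds: a sum $Z$ of independent indicator variables with mean $\mu$ satisfies $\Prob(Z\leq\mu/2)\leq e^{-\mu/8}$ and $\Prob(Z\geq2\mu)\leq e^{-\mu/3}$. We write $[k]=\{1,\dots,k\}$.

\begin{construction}
Take disjoint \textbf{classes} $V_1,\dots,V_k$ of order $k^3$, and divide each into $k$ \textbf{cells} of order $k^2$. For all $i<j$ make the following choices, uniformly and independently.
\begin{itemize}
\item Each $v\in V_j$ gives every cell $Q\subseteq V_i$ two values $f_v(Q)\in[2k]$ and $g_v(Q)\in[k]$, subject to $f_v$ being injective on the cells of $V_i$.
\item Each $u\in V_i$ chooses, for every $f\in[2k]$, an injection $h_{u,j,f}\colon[k]\to[2k]$.
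\end{itemize}
For $u\in Q\subseteq V_i$ and $v\in V_j$, put $f=f_v(Q)$, $g=g_v(Q)$, and $h=h_{u,j,f}(g)$. The edge $uv$ has \textbf{type} $(Q,j,f,g,h)$ and colour $(i+j \bmod k,\,f,\,h)$. The edges inside the classes are properly coloured with $k^3$ further colours. Call this coloured complete graph $H_k$.

Form $J_k^t$ by replacing each vertex of $H_k$ with a clique of order $t$ in one more colour. The other edges inherit their colours and types. Then $J_k^t$ has at most $5k^3+1$ colours.
\end{construction}

\begin{lemma}\label{types}
A monochromatic path in $J_k^t$ either lies in one class and has at most $2t$ vertices, or alternates between two classes and has all its edges of one type.
\end{lemma}
\begin{proof}
It suffices to show that the type of an edge between classes is determined by its colour and either one of its ends. The residue $i+j$ identifies the other class. If we know the end $v\in V_j$, then $f$ determines $Q$, and $g=g_v(Q)$. If we know the end $u\in V_i$, then $Q$ is its cell, and $h$ determines $g$ because $h_{u,j,f}$ is injective.
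\end{proof}

Fix a class $V_i$. A type $(Q,j,f,g,h)$ is \emph{incoming} if $j=i$, and \emph{outgoing} if $Q\subseteq V_i$. We sort the incoming types into \emph{groups} according to $Q$, and the outgoing types according to $(Q,j,f,g)$. A set of incoming and outgoing types is \emph{light} if it has at most $k^2/2$ members in each incoming group and at most $k/2$ in each outgoing group. Let $s=\frac13k^2\ln k$.

\begin{lemma}\label{random}
For large $k$, we can choose $H_k$ so that the following both hold.
\begin{enumerate}[(i)]
\item For all $Q,j,f,g$, at most $k$ vertices $v\in V_j$ have $f_v(Q)=f$ and $g_v(Q)=g$.
\item For every $i$ and every light set $\mathcal T$ of at most $s$ types, at least $k^{5/2}/2$ vertices of $V_i$ lie on no edge with type in $\mathcal T$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each count in (i) is binomial with mean $k/2$, so (i) holds with probability $1-o(1)$.

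Fix $i$ and $\mathcal T$. Say that $w\in V_i$ is \emph{missed} if $(f_w(Q),g_w(Q))\neq(f,g)$ for every incoming $(Q,i,f,g,h)\in\mathcal T$, and $h_{w,j,f}(g)\neq h$ for every outgoing $(Q,j,f,g,h)\in\mathcal T$ with $w\in Q$. A missed vertex is on no edge with type in $\mathcal T$, and different vertices are missed independently.

Reveal the choices of $w$ one value at a time. Whatever has been revealed, the next pair $(f_w(Q),g_w(Q))$ is uniform on at least $k^2$ possibilities, and the next value $h_{w,j,f}(g)$ on at least $k$. Let $\mathcal T$ contain $s_0$ incoming types, and $s_Q$ outgoing types with first entry $Q$. Since $1-z\geq4^{-z}$ on $[0,1/2]$, a vertex of the cell $Q$ is missed with probability at least $4^{-s_0/k^2-s_Q/k}$. By convexity, the expected number of missed vertices is at least $k^34^{-s/k^2}\geq k^{5/2}$. So (ii) fails for $i$ and $\mathcal T$ with probability at most $\exp(-k^{5/2}/8)$. There are at most $4k^6$ types, and hence only $\exp(O(k^2\ln^2k))$ choices of $i$ and $\mathcal T$.
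\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
Choose $H_k$ as in Lemma~\ref{random}, and suppose that $J_k^t$ is partitioned into at most $ks/2$ monochromatic paths. By Lemma~\ref{types}, some class $V_i$ meets at most $s$ of them. Call an incoming group \emph{heavy} if more than $k^2/2$ paths have their type in it, and an outgoing group heavy if more than $k/2$ do.

The edges of an incoming group have at most $k^2t$ ends outside $V_i$. By (i), those of an outgoing group have at most $kt$. Hence the paths of heavy groups contain at most $2st$ vertices outside $V_i$, and so at most $2st+s$ inside it. The paths lying within $V_i$ contain at most $2st$ vertices. The types of the remaining paths meeting $V_i$ form a light set, so by (ii) these paths miss at least $k^{5/2}t/2>5st$ vertices of $V_i$. This is a contradiction.

Thus more than $\frac16k^3\ln k$ paths are needed. If $k$ is the largest integer with $5k^3+1\leq r$, this is $(\frac1{90}-o(1))r\ln r$.
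\end{proof}

\section{Partitioning a coloured graph into $O(\alpha r\log r)$ monochromatic cycles}
We now turn to Theorem~\ref{main}. The \emph{order} of a cycle is its number of vertices. For a colour $c$, let $G_c$ be the spanning subgraph of $G$ formed by the edges of colour $c$, and let $N_c(x)$ be the neighbourhood of $x$ in $G_c$. We identify subgraphs with their vertex sets where this is convenient. The symbol $\log$ denotes the logarithm to base $2$, and all implied constants are absolute.

\begin{lemma}\label{sparse}
Let $\ell\geq2$ be an integer, and let $G$ be an $r$-edge coloured graph with no monochromatic cycle of order at least $\ell$. Then $G$ has average degree at most $r(\ell-1)$, and $|G|\leq\alpha(G)r\ell$.
\end{lemma}
\begin{proof}
By the Erd\H{o}s--Gallai theorem~\cite{EG}, a graph with no cycle of order at least $\ell$ has average degree at most $\ell-1$. Apply this to each colour. The second assertion follows from Tur\'an's bound $|G|\leq\alpha(G)(\bar d+1)$, where $\bar d$ is the average degree.
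\end{proof}

The proof of Theorem~\ref{main} has two ingredients. One is Theorem~\ref{neighbourhood}. The other provides the set $R$ to which it is applied.

\begin{theorem}\label{reservoir}
There are absolute constants $C_2\geq1$ and $\ell_0$ such that the following holds for all integers $\ell\geq\ell_0$. Let $G$ be an $r$-edge coloured graph on $\kappa\ell>0$ vertices with no monochromatic cycle of order at least $\ell$, and suppose that $\alpha(G)\leq\kappa(\log\ell)^2/r$. Then there are real numbers $T\geq2$ and $a>0$, and sets $R\subseteq F\subseteq V(G)$, with the following properties.
\begin{enumerate}[(i)]
\item $|R|\geq\kappa\ell/T^{C_2}$ and $\kappa\sqrt T\leq C_2ar$.
\item Every $x\in R$ satisfies $|N(x)\cap R|+1\leq|R|/(4a)$.
\item For every $X\subseteq R$, the set $F\setminus X$ can be partitioned into at most $C_2ar$ monochromatic cycles.
\end{enumerate}
\end{theorem}

The number $a$ will be the gain in independence number. Part (i) says that if $R$ is small, then this gain is correspondingly large.

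\subsection{Proof of Theorem~\ref{neighbourhood}}
We shall list each $N_c(x)$ in a random order, and join consecutive vertices by paths through disjoint random sets, called windows. These paths may pass through other neighbours of $x$. To deal with this, we divide $U$ into levels and let each level borrow only from the next one, much as in iterative absorption~\cite{BGKLMO}. The two estimates below are in the spirit of the sampling arguments of Karger, Klein, and Tarjan~\cite{KKT} and of Clarkson and Shor~\cite{CS}.

Let $\sigma=1/(4r)$, and make the following independent random choices.
\begin{itemize}
\item Each $u\in U$ gets a uniform \emph{time} in $(0,1)$. It has \emph{level} $j\geq1$ if its time is in $[2^{-j},2^{1-j})$. It is also declared \emph{spare} with probability $\sigma$.
\item Each $y\in R$ gets level $j\geq1$ with probability $2^{-j/2}/3$, and no level with the remaining probability.
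\item Each vertex of $U\cup R$ gets a uniform \emph{address} in $[0,1)$.
\end{itemize}
Throughout, $s$ ranges over $1,\frac12,\frac14,\dots$, and $I$ ranges over the dyadic intervals $[is,(i+1)s)\subseteq[0,1)$. The \emph{window} $W(j,I)$, of level $j$ and length $s=|I|$, consists of the vertices with address in $I$ which are either spare vertices of $U$ of level $j+1$, or vertices of $R$ of level $j$. It contains the vertices of $U$ and of $R$ independently, with respective probabilities
\begin{equation}\label{pq}
p=\sigma2^{-j-1}s\qquad\text{and}\qquad q=2^{-j/2}s/3.
\end{equation}
Two windows are disjoint if they have different levels or disjoint intervals.

A set $W\subseteq U\cup R$ \emph{splits} $x\in R$ in colour $c$ if $N_c(x)\cap W$ meets at least two components of $G_c[W]$. Let $\pi(x,c,j,s)$ be the probability that a given window of level $j$ and length $s$ does this, and let $\Pi(x,c,j)=\sum_s\pi(x,c,j,s)$.

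\begin{claim}\label{splitclaim}
For all $c$ and $j$ we have $\sum_{x\in R}\Pi(x,c,j)\leq3\sigma2^{-j/2}|U|$.
\end{claim}
\begin{proof}
Let $Z\subseteq U$ and $Y\subseteq R$ contain vertices independently with probabilities $p$ and $q$. For $u\in U$, let $z_u$ be the number of vertices of $U$ in the component of $u$ in $G_c[Z\cup Y\cup\{u\}]$. Put $\phi(p,q)=\sum_{u\in U}\E(1/z_u)$. Then $0\leq\phi\leq|U|$, and $\phi$ is non-increasing in $p$. Also $p\,\phi(p,q)$ is the expected number of components of $G_c[Z\cup Y]$ which meet $Z$.

Form $Y'$ by keeping each vertex of $Y$ with probability $1/2$, and add the vertices of $Y\setminus Y'$ to $Z\cup Y'$ one at a time. The number of components meeting $Z$ never rises. It falls on adding $x$ whenever $Z\cup(Y\setminus\{x\})$ splits $x$. This event is independent of the event $x\in Y\setminus Y'$. With $p,q$ as in \eqref{pq} it has probability at least $\pi(x,c,j,s)$, since a set which splits $x$ cannot contain $x$. Therefore
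\[
\frac q2\sum_{x\in R}\pi(x,c,j,s)\leq p\big(\phi(p,q/2)-\phi(p,q)\big)\leq p\big(\phi(p/2,q/2)-\phi(p,q)\big).
\]
The ratio $2p/q=3\sigma2^{-j/2}$ does not depend on $s$, and the differences on the right telescope when summed over $s$.
\end{proof}

Fix $x\in R$. For each colour $c$, list $N_c(x)$ as $v_1,\dots,v_m$ in order of decreasing time, so that the levels do not decrease. We define two kinds of \emph{requests} of colour $c$.
\begin{itemize}
\item For $g<h$, the pair $(v_g,v_h)$ is an \emph{ordinary request} if $v_{g+1},\dots,v_{h-1}$ are all spare.
\item For $g<m$, the pair $(v_g,v_m)$ is a \emph{closing request} if $v_1,\dots,v_{g-1}$ are all spare.
\end{itemize}
A pair of both kinds counts as two requests. The level of a request is that of its second vertex. A window \emph{serves} a pair in $N_c(x)$ if the pair is joined by a path in $G_c$ with all its interior vertices in the window. Let $b_c(j,I)$ be the number of requests of colour $c$ and level $j$ which $W(j,I)$ does not serve.

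\begin{claim}\label{serveclaim}
Let $m=|N_c(x)|\geq2$, $s=|I|$, and $\pi=\pi(x,c,j,s)$, and let $p$ be as in \eqref{pq}. Then
\[
\E\min\big(1,s\,b_c(j,I)\big)\leq\frac{65}{\sigma}\left(\pi+\min\Big(pm,\frac{\pi}{pm}\Big)\right).
\]
\end{claim}
\begin{proof}
Write $N=N_c(x)$ and condition on the set $W=W(j,I)$. Both vertices of a request of level $j$ have level at most $j$, and so lie in $N\setminus W$. Let $m'=|N\setminus W|$. Outcomes with $m'\leq1$ contribute nothing, and we ignore them.

Each $v\in N\setminus W$ has level $j$ with conditional probability $2^{-j}/(1-p)\leq2^{1-j}$. Given also all the times, the vertices of level at most $j$ are still spare independently with probability $\sigma$. So a vertex of level $j$ is, on average, the second vertex of at most $2/(1-\sigma)\leq4$ requests. The expected number of requests of colour $c$ and level $j$ is therefore at most $8\cdot2^{-j}m'$. By symmetry, this is shared equally among the $\binom{m'}2$ pairs in $N\setminus W$. Let $L$ be the number of these pairs which $W$ does not serve. Since $L$ depends only on $W$,
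\begin{equation}\label{conditional}
\E\big(s\,b_c(j,I)\mid W\big)\leq\frac{16\cdot2^{-j}sL}{m'-1}=\frac{32}{\sigma}\cdot\frac{pL}{m'-1}.
\end{equation}
We bound the contributions of three kinds of outcome, using the fact that
\begin{equation}\label{addone}
p\,\Prob(W=S)\leq\Prob(W=S\cup\{u\})\qquad\text{for }u\in U\setminus S.
\end{equation}

The outcomes in which $W$ splits $x$ contribute at most $\pi$.

Suppose that $N\cap W$ is nonempty and lies in one component $K$ of $G_c[W]$. Let $L_1$ be the number of $u\in N\setminus W$ with no neighbour in $K$ in colour $c$. Every unserved pair contains such a vertex, so $L\leq(m'-1)L_1$. For each such $u$, the set $W\cup\{u\}$ splits $x$: exactly two of its components meet $N$, and one of them meets $N$ only in $u$. A given set arises in this way for at most two vertices $u$. By \eqref{addone}, these outcomes contribute at most $2\pi$ to $\E(pL_1)$. By \eqref{conditional}, they contribute at most $64\pi/\sigma$ to the expectation in the claim.

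Finally suppose that $N\cap W=\emptyset$, so that $m'=m$. If $\{u,v\}$ is unserved, then $W\cup\{u,v\}$ splits $x$, and this set determines the pair. By \eqref{addone}, these outcomes contribute at most $\pi$ to $\E(p^2L)$. We also have $L\leq\binom m2$. By \eqref{conditional}, their contribution is at most $(64/\sigma)\min(pm,\pi/(pm))$.
\end{proof}

Put $b(j,I)=\sum_cb_c(j,I)$, and define
\[
\Lambda(x)=\sum_{j\geq1}\sum_I|I|\min\big(1,|I|\,b(j,I)\big).
\]
As $s$ varies, $pm$ runs through a geometric progression of ratio $1/2$. Hence, for any $\Pi\geq 0$, we have $\sum_s\min(pm,\Pi/(pm))\leq4\sqrt\Pi$. There are $1/s$ intervals of length $s$, so Claim~\ref{serveclaim} gives
\begin{equation}\label{Lambda}
\E\Lambda(x)\leq\frac{65}\sigma\sum_{c,j}\Big(\Pi(x,c,j)+4\sqrt{\Pi(x,c,j)}\Big).
\end{equation}
By Claim~\ref{splitclaim}, the average of $\Pi(x,c,j)$ over $x\in R$ is at most $2^{-j/2}/(C_1r^4)\leq1$. By concavity, the average of the right side of \eqref{Lambda} is at most
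\[
260r\cdot r\sum_{j\geq1}\frac{5\cdot2^{-j/4}}{\sqrt{C_1}\,r^2}\leq\frac1{32}
\]
when $C_1$ is large. Choose $x$ with $\E\Lambda(x)\leq1/32$. Then $\Prob(\Lambda(x)\geq1/8)\leq1/4$. The probability that the last vertex of some $N_c(x)$ is spare is at most $r\sigma=1/4$. We fix an outcome in which $\Lambda(x)<1/8$ and none of these last vertices is spare.

\begin{claim}\label{packing}
Each request can be given a window of its own level which serves it, in such a way that these windows are pairwise disjoint.
\end{claim}
\begin{proof}
It is enough to treat one level $j$. Since $\Lambda(x)<1$, the window of length $1$ serves every request of this level. For such a request $e$, let $s_e$ be the least $s$ for which at least half of the windows of length $s$ serve $e$. There is a least such $s$, because an empty window serves nothing.

Let $n_s$ be the number of requests with $s_e=2s$. On average, a window of length $s$ fails to serve at least half of them. By concavity of $z\mapsto\min(1,sz)$,
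\[
\sum_{|I|=s}s\min\big(1,s\,b(j,I)\big)\geq\tfrac12\min(1,sn_s).
\]
So $\sum_s\min(1,sn_s)<1/4$, and hence $\sum_es_e=2\sum_ssn_s<1/2$. Now give out disjoint intervals, one of length $s_e$ to each $e$, in order of decreasing length. When we reach $e$, the earlier intervals are unions of dyadic intervals of length $s_e$, and have total length less than $1/2$. So one of the windows serving $e$ is still available.
\end{proof}

For each request fix a path through its window. These paths have disjoint interiors. We decide which of them to use by going through the levels $j=1,2,\dots$ in turn. Call a vertex of $U$ of level $j$ \emph{free} if it is not in the interior of a path used at level $j-1$. A vertex which is not free is spare.

For each colour $c$, consider every free $v\in N_c(x)$ of level $j$, other than the first free vertex of $N_c(x)$. The preceding free vertex of $N_c(x)$ forms an ordinary request with $v$, and we use its path. If $v$ is the last vertex of $N_c(x)$, then the first free vertex forms a closing request with $v$, and we use that path too.

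The last vertex of each nonempty $N_c(x)$ is free. So the paths used in colour $c$ form a cycle through all the free vertices of $N_c(x)$, unless there is only one such vertex, in which case we take that vertex as our cycle. A free vertex is in the interior of no used path, and the sets $N_c(x)$ are disjoint. Hence the cycles are disjoint. A neighbour of $x$ which is not free lies on a used path by definition. This proves Theorem~\ref{neighbourhood}.\qed

\subsection{Proof of Theorem~\ref{reservoir}}
The colour classes may all be bipartite, so a single monochromatic cycle can only be expected to take in vertices in pairs.

\begin{definition}
An \textbf{absorber} of \textbf{size} $m$ and \textbf{capacity} $b$ consists of a cycle $A$ and a matching of $m$ edges, disjoint from $A$, between two sets $P$ and $Q$ of order $m$. We require that $A\cup P'\cup Q'$ is the vertex set of a cycle whenever $P'\subseteq P$, $Q'\subseteq Q$, and $|P'|=|Q'|\leq b$. The sets $P$ and $Q$ are its \textbf{sides}.
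\end{definition}

Discarding edges of the matching gives smaller absorbers of the same capacity. The next lemma combines three familiar ideas. Graphs without long cycles have small dense subgraphs (compare~\cite{CFS}), dependent random choice gives many paths of length three~\cite{FS}, and absorbing paths can be selected at random~\cite{RRS}. For us it is important that the size of the absorber does not depend on $\tau$.

\begin{lemma}\label{absorber}
For every $0<\eta\leq1/200$ there is a constant $C_\eta\geq7$ with the following property. Let $\tau\geq2$ and $d\geq\tau^{2C_\eta}$, where $\ell=\tau d$ is an integer. Every graph with average degree at least $d$ and no cycle of order at least $\ell$ contains an absorber of size at least $d/100$ and capacity $d/\tau^{C_\eta}$, whose cycle has at most $\eta d$ vertices.
\end{lemma}
\begin{proof}
Pass to a connected bipartite subgraph $H_0$ of minimum degree at least $d/4$. We first find a subgraph $H$ of $H_0$ with $N\leq3\ell$ vertices and minimum degree at least $h=\lceil d/16\rceil$. If $|H_0|\leq\ell$, take $H=H_0$. Otherwise take a depth-first search tree, and a deepest vertex $v$ whose subtree has more than $\ell$ vertices. Some union $B$ of subtrees rooted at children of $v$ has $\ell\leq|B|\leq2\ell$. An edge leaving $B$ ends on the path from $v$ to the root. As there are no long cycles, it ends at one of the first $\ell$ vertices of this path. So the edges meeting $B$, of which there are at least $d|B|/8$, span at most $|B|+\ell\leq\min(2|B|,3\ell)$ vertices. They form a graph of average degree at least $d/8$, which contains the required $H$.

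From now on we work in $H$. Let its classes be $X$ and $Y$, and put
\[
\beta=\frac hN\geq\frac1{48\tau},\quad\epsilon=\frac{\beta^4}{64},\quad\zeta=\frac{\beta^2\epsilon}{16},\quad\mu=\Big(\frac\zeta2\Big)^5,\quad s=\Big\lfloor\frac{\eta\mu N}{1000}\Big\rfloor.
\]
Since $N\geq d/16$ and $\tau\geq2$, a large enough $C_\eta$ ensures that $\mu s/4\geq d/\tau^{C_\eta}\geq\sqrt d$. It also makes $d$ and $\zeta N$ as large as we need.

Call an ordered pair of vertices of $X$ \emph{bad} if it has fewer than $\epsilon N$ common neighbours. As $|Y|\geq h$, some $y\in Y$ has at most $\epsilon N^3/h=\beta h^2/64$ bad pairs in its neighbourhood. Hence there is a set $P_1\subseteq N(y)$ with $|P_1|\geq h/2$, in which each vertex forms a bad pair with at most $\beta h/32$ others.

Let $Q_1$ be the set of vertices with at least $\beta|P_1|/4$ neighbours in $P_1$. At most $h|P_1|/4$ edges go from $P_1$ to $Y\setminus Q_1$. So at least half the vertices of $P_1$ have at least $h/2$ neighbours in $Q_1$. Greedily we obtain a matching $M$ of at least $h/4\geq d/64$ edges between $P_1$ and $Q_1$.

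For $p\in P_1$ and $q\in Q_1$, a \emph{slot} for $(p,q)$ is a path $p_0y_1p_1y_2p_2$ with $p_0,p_1,p_2\in N(q)\cap P_1$ and $y_1,y_2\in N(p)$. If a slot avoids $p$ and $q$, it can be replaced by the path
\begin{equation}\label{replace}
p_0\,y_1\,p\,y_2\,p_1\,q\,p_2.
\end{equation}
At least $\beta h/8-\beta h/32\geq\beta h/16$ vertices of $N(q)\cap P_1$ have $\epsilon N$ or more neighbours in $N(p)$. Thus there are at least $\zeta N^2$ edges between these two sets. These edges contain a subgraph of minimum degree at least $\zeta N$, so $(p,q)$ has at least $\mu N^5$ slots, counted as sequences.

Choose $s$ sequences in $V(H)^5$ uniformly and independently. With probability at least $1-N^2e^{-\mu s/8}>1/2$, every pair $(p,q)$ has at least $\mu s/2$ slots among them. With probability at least $1/2$, at most $25s^2/N\leq\mu s/8$ pairs of sequences share a vertex. Fix a choice with both properties. Delete the sequences which meet another, and those which are not a slot for any pair. We are left with at most $s$ disjoint slots, including at least $\mu s/4$ for every $(p,q)$.

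For any two vertices of $P_1$, at least $h/4$ vertices of $P_1$ form a bad pair with neither of them. Since $8s<\min(h/4,\epsilon N)$, we can greedily join the slots into a cycle $A$, using paths with three new interior vertices each. Then $|A|\leq8s\leq\eta d$. At least $d/64-\eta d\geq d/100$ edges of $M$ avoid $A$. Let $P\subseteq P_1$ and $Q\subseteq Q_1$ consist of their ends. Given $P'\subseteq P$ and $Q'\subseteq Q$ with $|P'|=|Q'|\leq\mu s/4$, pair them off arbitrarily, give each pair its own slot, and apply \eqref{replace}.
\end{proof}

To remove the requirement $|P'|=|Q'|$, we use two overlapping families of absorbers. A vertex lying in sides of two absorbers can go to either of them, and this passes an imbalance from one absorber to another. We arrange that the resulting system is far from bipartite. Robust matching conditions of a similar kind were used for cycle partitions in~\cite{KLLP}.

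\begin{proof}[Proof of Theorem~\ref{reservoir}]
We assume throughout that $\ell_0$ is large.

\medskip\noindent\textbf{Step 1: an evenly dense subset.}
Choose a nonempty $S\subseteq V(G)$ maximising $|S|^2/(\Delta(G[S])+1)$, where $\Delta$ denotes maximum degree. Put $n=|S|$ and $D=\Delta(G[S])+1$. If a nonempty set $S'$ induces average degree $\bar d$, then at least half of its vertices have degree at most $2\bar d$ in it. So
\begin{equation}\label{even}
\frac{|S'|^2}{4(2\bar d+1)}\leq\frac{n^2}D.
\end{equation}
By Lemma~\ref{sparse} we always have $2\bar d+1\leq2r\ell$. Taking $S'=S$ shows that $T=16r\ell/D$ is at least $2$. Taking $S'=V(G)$ gives
\begin{equation}\label{nT}
n\geq\frac{\kappa\ell}{\sqrt T}\qquad\text{and}\qquad\frac nD\geq\frac{\kappa\sqrt T}{16r}.
\end{equation}
As $n/D\leq\alpha(G)$, it follows that $T\leq256(\log\ell)^4$. In particular $D/r=16\ell/T$ is large. By \eqref{even}, every set of at least $n/10$ vertices of $S$ spans at least $c_1nD$ edges, where $c_1=1/20000$. Put
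\begin{gather*}
d=\frac{c_1D}r,\qquad\tau=\frac\ell d=1250T,\qquad\eta=\frac{c_1^2}{10^6},\\
m=\Big\lfloor\frac d{100}\Big\rfloor,\qquad m'=\Big\lfloor\frac{c_1m}{100}\Big\rfloor,\qquad b=\Big\lfloor\frac d{\tau^{C_\eta}}\Big\rfloor.
\end{gather*}
Since $\tau=O((\log\ell)^4)$, we have $d\geq\tau^{2C_\eta}$, and $m$, $m'$, and $b$ are all large. Any $c_1nD/2$ edges inside $S$ contain a monochromatic graph of average degree at least $d$. By Lemma~\ref{absorber}, they contain a monochromatic absorber of capacity $b$, and of size $m$ or $m'$ as we prefer, whose cycle has at most $\eta d\leq c_1m'/10$ vertices.

\medskip\noindent\textbf{Step 2: two families of absorbers.}
Choose disjoint absorbers of size $m$ in $S$ for as long as $n/2$ vertices are unused. This is the \emph{first family}. If it has $k$ members, then $n/5\leq km\leq n/2$. Let $W_0$ be the union of their sides. A \emph{half} is a union of $k$ sides, one from each of these absorbers. There are $2^k$ halves, each of order $|W_0|/2\geq n/5$.

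The \emph{second family} consists of $k'=\lfloor n/(30m')\rfloor\geq n/(40m')$ absorbers of size $m'$, which lie in $W_0$ and are disjoint from each other. We choose them one at a time by the multiplicative weights method. Give a half $J$ the weight $\exp(-e_J/m')$, where $e_J$ counts the matching edges of the second family chosen so far which lie inside $J$.

At any stage the second family occupies at most $3m'k'\leq n/10$ vertices. So the unoccupied vertices of each half span at least $c_1nD$ edges. For an edge $e$ with unoccupied ends, let $w(e)$ be the proportion of the total weight carried by the halves containing $e$. Then $\sum_ew(e)\geq c_1nD$. There are at most $nD/2$ edges in $S$, so at least $c_1nD/2$ edges have $w(e)\geq c_1$. Choose the next absorber among these edges. If $z_J$ is the proportion of its matching edges inside $J$, then the weighted average of $z_J$ is at least $c_1$. Since $e^{-z}\leq1-z/2$ on $[0,1]$, the total weight is multiplied by at most $1-c_1/2$.

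At the end, every half satisfies $\exp(-e_J/m')\leq2^k\exp(-c_1k'/2)$. We have $k\leq n/(2m)\leq c_1k'/4$. So, with $c_2=c_1/160$,
\begin{equation}\label{eJ}
e_J\geq c_1m'k'/4\geq c_2n\qquad\text{for every half }J.
\end{equation}
The total number of absorbers is $K=k+k'=O(rn/D)$.

\medskip\noindent\textbf{Step 3: an auxiliary graph.}
Obtain $W_1$ from $W_0$ by deleting the cycles of the second family, which have at most $c_2n$ vertices altogether. The $K$ cycles of our absorbers are disjoint from each other and from $W_1$. Define a graph $\Gamma$ on $W_1$ by joining two vertices if they are on opposite sides of some absorber. An independent set of $\Gamma$ lies in a half $J$, and misses an end of each of the $e_J$ disjoint edges in \eqref{eJ}. Therefore
\[
\alpha(\Gamma)\leq|W_0|/2-c_2n\leq(|W_1|-c_2n)/2.
\]
Let $B_0$ be a largest independent set of $\Gamma$ with $|N_\Gamma(B_0)|\leq(1+c_2)|B_0|$. It may be empty. Put $W_2=W_1\setminus(B_0\cup N_\Gamma(B_0))$. Then $|W_2|\geq|W_1|-(2+c_2)|B_0|\geq c_2n/2$. By the choice of $B_0$,
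\begin{equation}\label{expand}
|N_\Gamma(B)\cap W_2|\geq(1+c_2)|B|\qquad\text{for every $B\subseteq W_2$ independent in $\Gamma$}.
\end{equation}
Let $\mathcal S$ be a collection of sides containing at most one side of each absorber. Let $B_{\mathcal S}$ be the set of vertices of $W_2$ which lie in no side outside $\mathcal S$. This set is independent in $\Gamma$. There are at most $3^K$ such collections.

\medskip\noindent\textbf{Step 4: random thinning.}
Let $\rho=b/(4m)$ and $\rho'=c_2\rho/2$. Form disjoint sets $W$ and $R_0$ by independently putting each vertex of $W_2$ in $W$ with probability $\rho$, and in $R_0$ with probability $\rho'$. We claim that the following all hold with positive probability.
\begin{enumerate}[(a)]
\item For every $\mathcal S$, the number $Z_{\mathcal S}=|B_{\mathcal S}\cap(W\cup R_0)|-|N_\Gamma(B_{\mathcal S})\cap W|$ is at most $O(K)$.
\item The sum of $\max(0,|P\cap(W\cup R_0)|-b)$ over all absorbers, where $P$ denotes the first side, is at most $3K$.
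\item $|R_0|\geq\rho'|W_2|/2$, and $R_0$ spans at most $5\rho'^2|W_2|D$ edges of $G$.
\end{enumerate}
For (a), define $\lambda>0$ by $e^\lambda=(1+c_2)/(1+c_2/2)$. By \eqref{expand},
\[
\E e^{\lambda Z_{\mathcal S}}\leq\exp\Big(\rho|B_{\mathcal S}|\big((1+c_2/2)(e^\lambda-1)-(1+c_2)(1-e^{-\lambda})\big)\Big)=1.
\]
So some $Z_{\mathcal S}$ exceeds $4K/\lambda$ with probability at most $3^Ke^{-4K}<1/10$. For (b), each variable $Z=|P\cap(W\cup R_0)|$ has mean and variance at most $b/2$. Hence $\max(0,Z-b)\leq(Z-\E Z)^2/(2b)$, which has mean at most $1/4$. So (b) fails with probability at most $1/12$. Finally $\rho'|W_2|=\Omega(b)$ is large, so by the bounds of Chernoff and Markov, (c) fails with probability at most $1/5$.

Fix such $W$ and $R_0$. Let $F$ be the union of $W$, $R_0$, and the $K$ cycles. Let $R$ be the set of vertices of $R_0$ with at most $40\rho'D$ neighbours in $R_0$, and let $a=c_2n/(1400D)$. By (c), we have $|R|\geq|R_0|/2\geq c_2\rho'n/8$. As $\rho'\geq T^{-O(1)}$ and $T\geq2$, part (i) follows from \eqref{nT}. As $\rho'D\geq1$, we have $40\rho'D+1\leq41\rho'D\leq|R|/(4a)$, which gives (ii).

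\medskip\noindent\textbf{Step 5: partitioning $F\setminus X$.}
Let $X\subseteq R$ and $\Gamma'=\Gamma[W\cup(R_0\setminus X)]$. By the Tutte--Berge formula, the number of vertices missed by a maximum matching of $\Gamma'$ is the maximum, over vertex sets $Y$, of the number of odd components of $\Gamma'-Y$ minus $|Y|$. Fix $Y$. The edges of $\Gamma'-Y$ are covered by $K$ complete bipartite subgraphs, so at most $K$ of its components contain an edge.

Let $B$ be the set of isolated vertices of $\Gamma'-Y$, and let $\mathcal S$ be the collection of sides which meet $B$. As $B$ is independent, $\mathcal S$ contains at most one side of each absorber. We have $B\subseteq B_{\mathcal S}$ and $N_\Gamma(B_{\mathcal S})=N_\Gamma(B)$, while $N_\Gamma(B)\cap W\subseteq Y$. So $|B|-|Y|\leq Z_{\mathcal S}$. By (a), $\Gamma'$ has a matching which misses only $O(K)$ vertices.

Assign each edge of this matching to an absorber with one end on each side. By (b), after discarding at most $3K$ edges, no absorber is assigned more than $b$. The cycle of each absorber can now take in the ends of its edges. The $O(K)$ remaining vertices are used as single vertices. Since $K=O(ar)$, this proves (iii).
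\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Let $\alpha=\alpha(G)$ and $\theta=2^{1/(4C_2\log r)}$. Then $1<\theta\leq\sqrt2$ and $1/(\theta-1)=O(\log r)$. We remove monochromatic cycles in rounds.

Let $V\neq\emptyset$ be the set of uncovered vertices at the start of a round. For an integer $j$, let $n_j$ be the largest order of a subset of $V$ with no monochromatic cycle of order at least $2^j$, and let $\kappa_j=n_j/2^j$. We have $n_j=0$ for $j\leq0$, and $\kappa_j\leq\alpha r$ by Lemma~\ref{sparse}. Choose $i\geq1$ maximising $\kappa_i\theta^i=n_i(\theta/2)^i$, and call it the \emph{index} of the round. Put $\kappa=\kappa_i$ and $\ell=2^i$, so that
\begin{equation}\label{kappa}
\kappa_j\leq\kappa\theta^{i-j}\qquad\text{for all }j.
\end{equation}

\begin{claim}\label{greedy}
Let $t\geq1$ be an integer. From any subset of $V$ we can remove $O(\kappa\theta^t\log r)$ disjoint monochromatic cycles, leaving a set which has at most $\kappa\ell2^{-t/2}$ vertices and no monochromatic cycle of order at least $2^{i-t}$.
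\end{claim}
\begin{proof}
Keep removing a longest monochromatic cycle while it has order at least $2^{i-t}$. When we first remove a cycle of order less than $2^j$, there are at most $n_j$ vertices left. So we remove at most $2\kappa_j$ cycles with order in $[2^{j-1},2^j)$. By \eqref{kappa}, the total number is at most $\sum_{j>i-t}2\kappa_j\leq2\kappa\theta^t/(\theta-1)$, and at most $n_{i-t}\leq\kappa\ell(\theta/2)^t$ vertices remain.
\end{proof}

There are two cases.

\medskip\noindent\textbf{Case 1:} Suppose that $\ell<\ell_0$ or $\kappa\leq\alpha r/i^2$. Either way, $\kappa=O(\alpha r/i^2)$. The round consists of applying Claim~\ref{greedy} to $V$ with $t=1$. It uses $O(\alpha r\log r/i^2)$ cycles.

\medskip\noindent\textbf{Case 2:} Suppose that $\ell\geq\ell_0$ and $\kappa>\alpha r/i^2$. Take a subset of $V$ of order $\kappa\ell$ with no monochromatic cycle of order at least $\ell$. Its independence number is at most $\alpha<\kappa(\log\ell)^2/r$, so Theorem~\ref{reservoir} applies to it and gives $T$, $a$, $R$, and $F$. Apply Claim~\ref{greedy} to $V\setminus F$ with
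\[
t=\big\lceil2\log\big(2C_1r^3T^{C_2}\big)\big\rceil.
\]
The choice of $\theta$ gives $\theta^t=O(\sqrt T)$. By part (i) of Theorem~\ref{reservoir}, we use $O(ar\log r)$ cycles, and we leave a set $U$ with $|U|\leq|R|/(2C_1r^3)$.

We now apply Theorem~\ref{neighbourhood} a total of $\lceil a\rceil$ times, obtaining vertices $x_1,\dots,x_{\lceil a\rceil}$ and removing the corresponding cycles. Each time, the small class is the uncovered part of $U$. The large class consists of the uncovered vertices of $R$ which are neither equal nor adjacent to an earlier $x_h$. The earlier cycles contain at most $|U|\leq|R|/4$ vertices of $R$. There are fewer than $a$ earlier vertices $x_h$, and by (ii) they exclude at most $|R|/4$ more. So the large class has at least $|R|/2\geq C_1r^3|U|$ vertices, as required.

Let $X\subseteq R$ be the set of vertices of $R$ on these cycles, and finish the round by partitioning $F\setminus X$ using (iii). The round uses $O(\lceil a\rceil r\log r)$ cycles. The vertices $x_1,\dots,x_{\lceil a\rceil}$ form an independent set in $F$, and have no neighbours in the new uncovered set $V'\subseteq U$. Hence
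\begin{equation}\label{drop}
\alpha(G[V'])\leq\alpha(G[V])-\lceil a\rceil.
\end{equation}

\medskip
In both cases the new uncovered set has no monochromatic cycle of order at least $2^{i-1}$. If it is nonempty, then in the next round $n_j$ is constant for $j\geq i-1$, and so the next index is at most $i-1$. Thus the indices strictly decrease, and the process ends with every vertex covered. Since $\sum_i1/i^2$ converges, the rounds in Case~1 use $O(\alpha r\log r)$ cycles altogether. By \eqref{drop}, the numbers $\lceil a\rceil$ sum to at most $\alpha$, so the same is true of the rounds in Case~2.\qed

\section{Discussion}
A colouring is \emph{$r$-local} if each vertex is on edges of at most $r$ colours, however many colours there are in total. Conlon and Stein~\cite{ConlonStein} proved that $O(r^2\log r)$ cycles partition an $r$-locally coloured complete graph. Theorems~\ref{main} and~\ref{neighbourhood} both hold for $r$-local colourings, with two changes to the proofs.

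First, an $r$-locally coloured graph of average degree $\bar d$ still has a monochromatic subgraph of average degree at least $\bar d/r$, as one sees by deleting the isolated vertices of each colour class. This is all that Lemma~\ref{sparse} and Theorem~\ref{reservoir} need. Second, in Claim~\ref{splitclaim} we may replace $|U|$ by the number of vertices of $U$ on an edge of colour $c$, and these numbers sum to at most $r|U|$. At most $r|R|$ pairs $(x,c)$ have $N_c(x)\neq\emptyset$, so concavity gives the same bound on the average of \eqref{Lambda}.

The constant in Theorem~\ref{main} is large, and we have not tried to reduce it. We do not know whether $p(1,r)/(r\log r)$ tends to a limit. Corollary~\ref{order} shows that disjoint unions of cliques are extremal up to a constant factor. It is possible that this feature of Conjecture~\ref{conjS} holds in a stronger form.

\begin{conjecture}
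As $r\to\infty$ we have $p(\alpha,r)=(1+o(1))\,\alpha\,p(1,r)$, uniformly in $\alpha$.
\end{conjecture}

Our proof covers the neighbourhoods of many vertices in each round and shares the cost among them. The following statement would be an exact analogue of P\'osa's argument, and would imply Theorem~\ref{main} by induction.

\begin{conjecture}
Every nonempty $r$-edge coloured graph has a vertex $x$ such that $N(x)\cup\{x\}$ can be covered by $O(r\log r)$ vertex-disjoint monochromatic cycles.
\end{conjecture}

\end{document}
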